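# Isometry groups of spatially compact spacetimes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monclair proved that the isometry group of a spatially compact Lorentz surface, when it acts non-properly, embeds in a finite cover of $\mathrm{PSL}(2,\mathbb R)$. We treat all dimensions. The group of time-orientation-preserving isometries of any smooth spatially compact spacetime is, modulo a compact normal subgroup, a closed subgroup of the de Sitter group of the same dimension. No assumption is made on the curvature, on completeness, or on connectedness of the group.

## 1. Introduction

A *spacetime* is a connected, time-oriented $C^\infty$ Lorentz manifold $M$, of dimension $n+1\ge2$. It is *spatially compact* if it is globally hyperbolic with a compact Cauchy hypersurface. Let $G$ be its Lie group of time-orientation-preserving isometries. For de Sitter space $\mathrm{dS}_{n+1}$ this group is $\mathrm O^+(1,n+1)=\mathrm{Isom}(\mathbb H^{n+1})$.

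### Previous results

* For spatially compact surfaces with a non-proper isometry group, Monclair [M1] proved that the orientation-preserving subgroup of $G$ has a faithful representation in a finite cover $\mathrm{PSL}_k(2,\mathbb R)$. This representation is semi-conjugate to the action on null geodesics. A class of continuous metrics on surfaces is treated in [M2].
* In any dimension, García-Heveling and Zeghib [GZ] proved that if $M$ is causal and has no future observer horizons, then $G$ acts properly and is a compact extension of $\{0\}$, $\mathbb Z$ or $\mathbb R$.
* Kowalsky [K] proved that a connected simple Lie group with finite centre acting non-trivially and non-properly on a Lorentz manifold is locally isomorphic to $\mathrm{SO}(1,k)$ or $\mathrm{SO}(2,k)$.

The introduction of [GZ] calls the classification of globally hyperbolic spacetimes with non-proper isometry group "a largely open question". It names Monclair's two-dimensional papers as essentially the only work on it.

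### The new result

Fix a smooth spacelike Cauchy hypersurface $\Sigma$ as in (T1) below. When $G$ acts non-properly, we show that the limits of $g\Sigma$ as $g\to\infty$ are totally geodesic null hypersurfaces. We call their connected components *horizons*. They form a compact $G$-space $\mathcal C$.

A homomorphism is *proper* if it is continuous with compact kernel and closed image. Equivalently, it is a proper continuous map.

**Theorem.** *For every spatially compact spacetime $M$ of dimension $n+1$ there is a proper homomorphism*
$$\rho:G\longrightarrow \mathrm O^+(1,n+1).$$
*More precisely, exactly one of the following holds.*

1. *$G$ acts properly, and it has a proper homomorphism to $\mathbb R$.*
2. *$G$ acts non-properly with a finite orbit in $\mathcal C$, and it has a proper homomorphism to the similarity group of $\mathbb R^n$.*
3. *$G$ acts non-properly with no finite orbit in $\mathcal C$, and no horizon separates $M$. There are a proper homomorphism $G\to\mathrm{PGL}(2,\mathbb R)$ and a continuous equivariant surjection $\mathcal C\to\mathbb{RP}^1$.*
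4. *$G$ acts non-properly with no finite orbit in $\mathcal C$, and every horizon separates $M$. Then $\rho$ can be chosen so that $\mathcal C$ is equivariantly homeomorphic to the limit set of $\rho(G)$ in $\mathbb S^n$.*

The targets in (1)–(3) are closed subgroups of $\mathrm O^+(1,n+1)$. Case (3) is the analogue of Monclair's semi-conjugacy. Case (4) occurs only in dimension at least three.

De Sitter space shows that the target cannot be made smaller. The compact kernel is unavoidable for $n\geq 2$, because $\mathrm{dS}_2\times\mathbb T^{n-1}$ carries a faithful action of $\mathbb T^n$, and $\mathbb T^n$ does not embed in $\mathrm O^+(1,n+1)$. The new content is in dimension at least three. For surfaces, [M1] needs only a $C^2$ metric and gives a faithful representation in a finite cover.

**Corollary.**

(a) *A torsion-free group is a discrete subgroup of $G$ for some spatially compact $(n+1)$-dimensional spacetime if and only if it is the fundamental group of a complete hyperbolic $(n+1)$-manifold.*

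(b) *Every homomorphism from a discrete group with property (T) to $G$ has relatively compact image.*

*Proof.* For (a), $\rho$ is injective with discrete image on such a subgroup. De Sitter space gives the converse. For (b), a group with property (T) acting isometrically on $\mathbb H^{n+1}$ fixes a point [BHV, Chapter 2]. ∎

### Results used

**(T1)** [BS] One can write $M=\mathbb R\times\Sigma$ with metric $-N^2dt^2+h_t$, all levels of $t$ being Cauchy hypersurfaces. We identify $\Sigma$ with $\{t=0\}$ and write $\nu$ for its future unit normal.

**(T2)** $G$ acts properly on the orthonormal frame bundle. See [GZ, §2].

**(T3)** [T, H, Ga, CJ] Let $\Gamma\subset\mathrm{Homeo}(\mathbb S^1)$ be a group. Suppose every sequence in $\Gamma$ has a subsequence that either converges in $\mathrm{Homeo}(\mathbb S^1)$ or *collapses*, meaning that it converges to a constant locally uniformly off one point. Then $\Gamma$ is conjugate to a subgroup of $\mathrm{PGL}(2,\mathbb R)$.

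**(T4)** [CTV, Appendix B] A locally compact group with a proper isometric action on a Euclidean space has a proper cocompact isometric action on a Euclidean space.

Three ideas are borrowed. That divergent sequences of Lorentz isometries produce totally geodesic null hypersurfaces goes back to D'Ambra–Gromov [DG] and Zeghib [Z]. The normalisation of null generators in §3 comes from the theory of isolated horizons [ABL]. The collapsing argument in §5 is modelled on [M1].

## 2. Horizons and their dynamics

For $g\in G$, the hypersurface $g\Sigma$ is a graph $t=f_g(x)$. Closed subsets of $M$ carry the Chabauty topology, which is compact and metrisable.

A *wall* is a non-empty, closed, achronal, embedded, totally geodesic null hypersurface $H$. A geodesic tangent to $H$ stays in $H$ for as long as it is defined. Hence the null generators of $H$ are inextendible, and each meets every $g\Sigma$ and every level of $t$ exactly once.

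The *trace* $S_H=H\cap\Sigma$ is a compact hypersurface of $\Sigma$, and $H\cong\mathbb R\times S_H$. Let $\pi_H:H\to S_H$ be the projection along generators. The degenerate metric of $H$ is the pull-back of the metric of $S_H$.

Two connected walls that are tangent at a point coincide. So distinct connected walls that meet do so transversally, along a spacelike submanifold. We then say that they *cross*.

**Lemma 2.1.** *Suppose that all $Y_i$ are walls, or that $Y_i=g_i\Sigma$ with $g_i\to\infty$. If $Y_i\to Y\ne\emptyset$, then $Y$ is a wall. Near each point of $Y$, the $Y_i$ are graphs $t=f_i(x)$ converging in $C^2$, and in $C^\infty$ in the case of walls.*

*Proof.* Each $Y_i$ is a closed graph over an open subset of $\Sigma$. Its slope is uniformly bounded on each slab $|t|\le t_0$, because its tangent planes are not timelike. So near a point of $Y$, the $f_i$ are defined on a fixed ball and bounded in $C^1$.

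Put $X_a=\partial_a+(\partial_af_i)\partial_t$ and $\theta_i=dt-df_i$. Then
$$\partial_a\partial_bf_i=\Phi_{ab}(x,f_i,df_i)+\theta_i(\nabla_{X_a}X_b),$$
where $\Phi$ is smooth and independent of $i$. For walls the last term is zero.

For $Y_i=g_i\Sigma$, with unit normal $\nu_i$, we have $\theta_i=\langle\nu_i,\cdot\rangle/\langle\nu_i,\partial_t\rangle$. By (T2), $|\langle\nu_i,\partial_t\rangle|\to\infty$ uniformly on slabs. The numbers $\langle\nu_i,\nabla_{X_a}X_b\rangle$ are bounded, since $\Sigma$ has bounded second fundamental form. So the last term tends uniformly to zero, and so does $\langle\theta_i,\theta_i\rangle$.

Arzelà–Ascoli and the equation give the stated convergence to a smooth, totally geodesic, null limit. The limit is achronal because chronology is an open relation. ∎

In particular, $Y_i\cap\Sigma$ is eventually a normal graph over $S_Y$ and converges to it. The connected walls therefore form a compact space.

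**Proposition 2.2.** *If $G$ acts properly, it has a proper homomorphism to $\mathbb R$. If not, $g\Sigma$ meets $\Sigma$ for every $g\in G$.*

*Proof.* The signed volume $v(g)$ between $\Sigma$ and $g\Sigma$ defines a continuous homomorphism $G\to\mathbb R$.

Suppose some $g\Sigma$ misses $\Sigma$. We may assume $g\Sigma\subset I^+(\Sigma)$, so $v(g)>0$ and $g^m\to\infty$. No wall lies in $\{t\ge0\}$ or in $\{t\le0\}$. By Lemma 2.1, $f_{g^m}\to\pm\infty$ uniformly as $m\to\pm\infty$.

Given $h\in G$, take the largest $m$ with $h\Sigma\subset J^+(g^m\Sigma)$. Then $g^{-m}h\Sigma$ lies in $\{t\geq0\}$ and meets the compact region between $\Sigma$ and $g\Sigma$. By Lemma 2.1 again, such elements $g^{-m}h$ lie in a compact set $K$. Thus $G=\langle g\rangle K$, and both the action and $v$ are proper.

If every $g\Sigma$ meets $\Sigma$ and the action is proper, then $G$ is compact. ∎

This proves (1). **From now on the action is non-proper.** Let $\Lambda$ be the set of limits of $g_i\Sigma$ with $g_i\to\infty$. It is a non-empty compact set of walls. The set $\mathcal C$ of their components, the *horizons*, is compact too.

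Co-orient each horizon $C$ towards the future, and let $[C]\in H^1(M;\mathbb Z)=H^1(\Sigma;\mathbb Z)$ be its dual class. This class is $G$-equivariant and locally constant on $\mathcal C$. It vanishes exactly when $C$ separates $M$. The classes of the components of any $H\in\Lambda$ sum to zero, since $S_H$ is isotopic to a regular level $\{f_{g_i}=0\}$.

Call a sequence $g_i\to\infty$ *prepared* if $g_i^{\pm1}\Sigma\to H^\pm$ and the isometries
$$g_i:W_i^-=\Sigma\cap g_i^{-1}\Sigma\longrightarrow W_i^+=\Sigma\cap g_i\Sigma$$
converge in $C^1$ to an isometry $\varphi:S_{H^-}\to S_{H^+}$. Every divergent sequence has a prepared subsequence. Indeed, once $H^\pm$ exist, the metrics of $W_i^\pm$ converge in $C^1$, so the isometries are bounded in $C^2$.

For components $R\subset H^-$ and $A\subset H^+$ with $\varphi(S_R)=S_A$, write $g_i:R\rightsquigarrow A$. This is a bijection between the components, and $g_i^{-1}:A\rightsquigarrow R$. Every horizon occurs as some $R$ and as some $A$. Norms of differentials refer to an auxiliary Riemannian metric.

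**Lemma 2.3.** *Let $g_i:R\rightsquigarrow A$.*

(a) *If $z_i\in g_i^{-1}\Sigma$ and $z_i\to z\in R$, then $g_iz_i\to y=\varphi(\pi_Rz)$ and $\|d_{z_i}g_i\|\to\infty$. Every limit of $d_{z_i}g_i/\|d_{z_i}g_i\|$ has the form $\langle\cdot,k^-\rangle k^+$, where $k^-$ and $k^+$ span the null directions of $T_zR$ and $T_yA$.*

(b) *If a horizon $C$ crosses $R$, then $g_iC\to A$. In particular, $C$ crosses at most one component of $H^-$.*

(c) *Let $\bar g_i\in\mathrm{Diff}(\Sigma)$ be $g_i$ followed by projection to $\Sigma$. It maps $W_i^-$ to $W_i^+$ and reverses the co-orientations inherited from $S_{H^\pm}$. Consequently, crossing horizons have opposite classes.*

*Proof.* (a) First take $w_i\in W_i^-$ with $w_i\to\pi_Rz$. Then $g_iw_i\to y$, and $d_{w_i}g_i$ diverges by (T2). By the Cartan decomposition of $\mathrm O(1,n)$, any normalised limit has the form $\langle\cdot,k^-\rangle k^+$ with $k^\pm$ null. The inverse is the adjoint, so it has the corresponding limit $\langle\cdot,k^+\rangle k^-$. Since $dg_i^{\pm1}(\nu)$ is normal to $g_i^{\pm1}\Sigma$, the vectors $k^\pm$ point along the generators of $H^\pm$.

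Now approximate the generator segment from $z$ to $\pi_Rz$, in $C^1$, by curves in $g_i^{-1}\Sigma$ from $z_i$ to $w_i$. Their induced lengths tend to zero. Their images are therefore curves in $\Sigma$ whose lengths tend to zero, so $g_iz_i\to y$.

Parallel transport along the image curves tends to the identity. Along the original curves it tends to parallel transport along the generator. Since $dg_i$ commutes with parallel transport, the assertion passes from $w_i$ to $z_i$.

(b) By transversality there are $z_i\in C\cap g_i^{-1}\Sigma$ converging to a point $z\in C\cap R$. The null direction of $C$ at $z$ is not orthogonal to $k^-$. By (a), every limit of $g_iC$ is tangent to $A$ at $y$, so it equals $A$.

(c) A point $x\in\Sigma$ is in the future of $g_i^{-1}\Sigma$ exactly when $f_{g_i}(\bar g_ix)>0$. This says that $\bar g_ix$ is in the past of $g_i\Sigma$. Hence the co-orientations are reversed, and $[g_iR]=-[A]$ for large $i$. If $C$ crosses $R$, then $[g_iC]=[A]$ for large $i$, by (b). ∎

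## 3. The affine geometry of a horizon

Let $C$ be a horizon and $S=S_C$. Let $\ell$ be a future null field tangent to $C$ with $\nabla_\ell\ell=0$. Write $\mathrm{Rm}$ for the curvature tensor.

**Lemma 3.1.** *For $X,Y\in TC$, we have $\mathrm{Rm}(\ell,X)\ell=0$ and $(\nabla_\ell\mathrm{Rm})(\ell,X)Y=0$.*

*Proof.* Use Lemma 2.3(a) with $R=C$. After extraction, the Cartan decomposition gives convergent null frames $(\ell_i,\underline\ell_i,e_i^1,\dots,e_i^{n-1})$ at $z_i$, and convergent null frames at $g_iz_i$, in which
$$dg_i=\mathrm{diag}(\varepsilon_i,\varepsilon_i^{-1},1,\dots,1),\qquad \varepsilon_i\to0.$$
The limit of $\ell_i$ is proportional to $\ell$. So any component of a $G$-invariant covariant tensor with more arguments $\ell$ than $\underline\ell$ vanishes in the limit frame. Apply this to $\mathrm{Rm}$ and $\nabla\mathrm{Rm}$. ∎

The map $(s,x)\mapsto\exp_x(s\ell)$ identifies $C$ with an open subset of $\mathbb R\times S$. This may be a proper subset, since generators may be incomplete. For vector fields $X,Y$ on $S$, extended independently of $s$,
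$$\nabla_X\ell=\nabla_\ell X=\omega(X)\ell,\qquad \nabla_XY=\nabla^S_XY+B_s(X,Y)\ell .$$
We have $\mathrm{Rm}(\ell,X)\ell=(\partial_s\omega)(X)\ell$, so $\omega$ is a one-form on $S$. Next,
$$\mathrm{Rm}(\ell,X)Y=Q(X,Y)\ell,\qquad Q=\partial_sB_s-\nabla^S\omega-\omega\otimes\omega .$$
Also $(\nabla_\ell\mathrm{Rm})(\ell,X)Y=(\partial_sQ)(X,Y)\ell$. Hence $Q$ is a tensor on $S$, and $B_s$ is affine in $s$.

It follows that a graph $s=u(x)$, wherever it lies in $C$, has second fundamental form $\mathrm{II}(u)\ell$, where
$$\mathrm{II}(u)=Du+B_0,\qquad Du=\mathrm{Hess}\,u+\omega\otimes du+du\otimes\omega+u\,(\nabla^S\omega+\omega\otimes\omega+Q).$$
We use this formula to define $\mathrm{II}(u)$ for every function $u$ on $S$.

Along a geodesic of $S$, the pair $(u,du)$ satisfies a linear differential system with source $Du$. Since $S$ is compact and connected, for every $x\in S$,
$$\|u\|_{C^2}\le c\,\big(|u(x)|+|du(x)|+\|Du\|_{C^0}\big).\tag{3.1}$$
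In particular, $E_C=\ker D$ has dimension at most $n$. We give it the $L^2$ norm.

If $u\in E_C$, $\gamma$ is a geodesic of $S$, and $\Omega'=\omega(\dot\gamma)$, then $y=e^\Omega\, u\circ\gamma$ satisfies
$$y''+Q(\dot\gamma,\dot\gamma)\,y=0.\tag{3.2}$$

**Normalisation.** Replacing $\ell$ by $e^f\ell$, with $f\in C^\infty(S)$, adds $df$ to $\omega$ and leaves $Q$ unchanged. By Hodge theory there is a unique choice $\ell_C$ for which $\omega$ is co-closed and $\int_S\log dt(\ell_C)=0$. We use it from now on. By Lemma 2.1 and elliptic regularity, $\ell_C,\omega,Q,B_0$ depend continuously on $C\in\mathcal C$ in the smooth topology.

An element $g\in G$ induces an isometry $\hat g=\pi_{gC}\circ g:S_C\to S_{gC}$. Co-closedness determines $\ell$ up to a constant factor. Therefore
$$g_*\ell_C=\lambda\,\ell_{gC}\quad\text{for a constant }\lambda=\lambda(g,C)>0,$$
and $\hat g$ preserves $\omega$ and $Q$. In our coordinates,
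$$g(s,x)=(\lambda s+u_g(\hat gx),\hat gx),$$
where $gS_C$ is the graph of $u_g$. So $g$ acts on functions by $g\cdot u=\lambda\hat g_*u+u_g$, and
$$\mathrm{II}(g\cdot u)=\lambda\,\hat g_*\mathrm{II}(u).\tag{3.3}$$
This holds for $u=0$ because $g$ is an isometry, and then for all $u$ because $\hat g$ preserves $D$.

## 4. The case of a finite orbit

Put $\mathrm{Sim}_d=(\mathbb R_{>0}\times\mathrm O(d))\ltimes\mathbb R^d$, including $\mathrm{Sim}_0=\mathbb R_{>0}$. It is a closed subgroup of $\mathrm{Sim}_n$ when $d\le n$. The next two lemmas prove (2).

**Lemma 4.1.** *The stabiliser of a horizon $C$ has a proper homomorphism to $\mathrm{Sim}_d$, where $d=\dim E_C\le n$.*

*Proof.* Let $\Pi$ be the $L^2$ projection onto $E_C$. It commutes with each $\hat g_*$, so $g\mapsto(\lambda,\hat g_*|_{E_C},\Pi u_g)$ is a continuous homomorphism.

Suppose the images of $g_i$ stay in a compact set, and put $u_i=u_{g_i}$. Then $\Pi u_i$ is bounded, and $Du_i$ is bounded by (3.3). If $\|u_i\|_{C^1}$ were unbounded, (3.1) would give a subsequence of $u_i/\|u_i\|_{C^1}$ converging to a non-zero element of $E_C\cap\ker\Pi$, which is impossible. So $u_i$ is bounded in $C^1$, and hence in $C^2$.

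After extraction, the maps $g_i$ converge locally in $C^1$ to a diffeomorphism $\gamma$ of $\mathbb R\times S$. The open set $\gamma(C)$ lies in the closure of $C$, so it meets $C$. Choose $z\in C$ with $\gamma z\in C$.

The maps $dg_i|_{T_zC}$ converge to an isomorphism onto $T_{\gamma z}C$. In a null frame, $\underline\ell$ is determined continuously by the other vectors. So $d_zg_i$ converges, and (T2) shows that $g_i$ subconverges in $G$. ∎

**Lemma 4.2.** *If an open subgroup $G_0\subset G$ of finite index has a proper homomorphism $\rho_0$ to $\mathrm{Sim}_d$ with $d\le n$, then $G$ has a proper homomorphism to $\mathrm{Sim}_n$.*

*Proof.* We begin with an observation. Let $L\subset\mathrm{Sim}(V)$ be a closed subgroup containing an element $h$ of ratio less than $1$. Put the origin at the fixed point of $h$. Choose $m_j\to\infty$ so that the orthogonal part of $h^{m_j}$ tends to the identity.

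The translations in $L$ form a closed $h$-invariant subgroup $V'$, which is therefore a vector subspace. If $x\mapsto Ax+b$ lies in $L$, conjugating by $h^{m_j}$ shows that $A\in L$, so $b\in V'$. Thus $L$ preserves $V'$. Restriction gives a proper homomorphism $L\to\mathrm{Sim}(V')$ whose image contains all translations.

Let $\lambda$ be the ratio of $\rho_0$. If $\lambda\not\equiv1$, the observation lets us assume that $\rho_0(G_0)$ contains all translations. If then $d=0$, replace $\rho_0$ by the action on $\mathbb R$ by the translations $\log\lambda$. If $d\ge1$, the modular function of $G_0$ is $\lambda^{\pm d}$, and it is the restriction of the modular function of $G$.

So in all cases we may assume that $\lambda$ extends to $G$. Consider the affine space
$$V=\{F:G\to\mathbb R^d \mid F(hx)=\rho_0(h)F(x)\text{ for }h\in G_0\},$$
with squared distance $\sum_{x\in G_0\backslash G}\lambda(x)^{-2}|F(x)-F'(x)|^2$. The group $G$ acts on $V$ by right translation, through similarities of ratio $\lambda$. The homomorphism $G\to\mathrm{Sim}(V)$ is proper, because evaluation at $1$ recovers $\rho_0$.

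Suppose $\lambda\not\equiv1$. The observation gives a proper homomorphism $G\to\mathrm{Sim}(V')$. The divisible group $V'$ lies in the image of $G_0$. Evaluation at $1$ is injective on $V'$, because its kernel is a vector space inside the image of the compact group $\ker\rho_0$. Hence $\dim V'\le d$.

Suppose $\lambda\equiv1$. By (T4), $G$ acts properly and cocompactly on some $\mathbb R^{d'}$, and so does $G_0$. Word balls of radius $r$ in $G_0$ then have Haar measure comparable to $r^{d'}$. The proper action on $\mathbb R^d$ bounds this measure by $O(r^d)$. Hence $d'\le d$. ∎

**From now on $G$ has no finite orbit in $\mathcal C$.** Minimal closed invariant sets of finite-index subgroups are therefore infinite and perfect.

## 5. Non-separating horizons

Suppose some horizon has class $\alpha\ne0$. We prove (3).

Let $\mathcal C_\pm$ be the compact sets of horizons of class $\pm\alpha$. By Lemma 2.3(c), each consists of pairwise disjoint horizons. Only finitely many classes occur, so the stabiliser $G_0$ of $\alpha$ has finite index in $G$. Fix a minimal $G_0$-set $X_+\subset\mathcal C_+$.

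The class $\alpha$ is primitive, being dual to a connected non-separating hypersurface. Let $\tilde M=\mathbb R\times\tilde\Sigma$ be the associated infinite cyclic cover, with deck generator $T$. Tildes denote sets of lifts.

A horizon of class $\pm\alpha$ lifts homeomorphically, and each lift cuts $\tilde M$ into two sides. Its *right* side is the one containing $T^mx$ for all large $m$, for each $x$. Write $C\prec C'$ if $C'$ lies in the right side of $C$. This is a strict partial order on $\tilde{\mathcal C}_+\cup\tilde{\mathcal C}_-$, and two distinct lifts are comparable exactly when they do not cross. The group $\tilde G_0$ preserves the order and commutes with $T$.

Let $V(C)$ be the signed volume in $\tilde\Sigma$ between a reference trace and the trace of $C$. The function $V$ is continuous and strictly increasing, and $V(TC)=V(C)+\mathrm{vol}\,\Sigma$. It identifies each of $\tilde{\mathcal C}_\pm$ with a closed periodic subset of $\mathbb R$.

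**Step 1. Every horizon $N\notin\mathcal C_+$ crosses a member of $X_+$.**

Otherwise $\alpha$ vanishes on $N$, and a lift $\tilde N$ lies between two consecutive elements $C\prec C'$ of $\tilde X_+$. The orbit of this gap is infinite modulo $T$. So there are $g_j\in\tilde G_0$ for which $V(g_jC)$ and $V(g_jC')$ have the same limit.

Then $g_jC$ and $g_jC'$ converge to the same lift, and $g_j\tilde N$ is squeezed between them. In $M$, the horizons $g_jN$ therefore converge to a member of $X_+$. This forces $[N]=\alpha$, a contradiction.

By Lemma 2.3(c), all horizons have class $\pm\alpha$. Thus none separates, and $[G:G_0]\le2$. Both signs occur in every $H\in\Lambda$, since the classes of its components sum to zero.

Choose a minimal $G_0$-set $X_-\subset\mathcal C_-$, taking $X_-=\gamma X_+$ if there is some $\gamma\in G\setminus G_0$. Collapsing the gaps of $\tilde X_\pm$ gives continuous monotone surjections $c_\pm:\tilde{\mathcal C}_\pm\to L_\pm\cong\mathbb R$. They are equivariant for minimal actions of $\tilde G_0$ on $L_\pm$.

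**Step 2. Crossing intervals.**

Let $g_i:R\rightsquigarrow A$ with $g_i\in G_0$, and let $N,\tilde A$ be lifts of $R,A$. Choose lifts $\tilde g_i$ that send the component of $\tilde W_i^-$ near $N$ to the component of $\tilde W_i^+$ near $\tilde A$. The curves in the proof of Lemma 2.3 lift, so
$$\tilde g_iC\to\tilde A\quad\text{for every lift } C\text{ crossing }N.\tag{5.1}$$
Such a sequence exists for every $N$, since we may multiply $g_i$ on the left by a fixed element. As $\tilde g_i$ commutes with $T$, at most one of the lifts $T^mC$ crosses $N$.

For $N\in\tilde{\mathcal C}_-$, the following numbers are therefore finite:
$$a(N)=\sup\{c_+(C):C\in\tilde X_+,\ C\prec N\},\qquad b(N)=\inf\{c_+(C):C\in\tilde X_+,\ N\prec C\}.$$
The members of $\tilde X_+$ crossing $N$ form a non-empty open subset of a perfect set, so $a(N)<b(N)$. Both functions are non-decreasing and $\tilde G_0$-equivariant.

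The map $\bar a(y)=\inf\{a(N):c_-(N)=y\}$ from $L_-$ to $L_+$ is monotone and equivariant. Its image is dense, so it is continuous and onto. The set where it is locally constant is open, invariant and not all of $L_-$, so it is empty. Thus $\bar a$ is a homeomorphism, and monotonicity gives $a=\bar a\circ c_-$. The same argument applies to $b$.

Identify $L_-$ with $L_+=L$ by $\bar a$. We obtain
$$a(N)=c_-(N),\qquad b(N)=\tau(c_-(N)),$$
where $\tau$ is a homeomorphism of $L$ that commutes with $\tilde G_0$ and satisfies $\tau(y)>y$.

**Step 3. The circle.**

Consider the pairs $(c_+(C),c_-(N))$ with $C\in\tilde X_+$ and $N\in\tilde X_-$. Those with $C\prec N$ have closure $\{x\le y\}$. Those with $N\prec C$ have closure $\{x\ge\tau y\}$.

An element $\gamma\in\tilde G\setminus\tilde G_0$ exchanges the two families and reverses $\prec$. It therefore preserves both regions and their boundaries. The first boundary shows that the two homeomorphisms of $L$ induced by $\gamma$ agree. The second shows that $\gamma\tau\gamma^{-1}=\tau^{-1}$. Hence all of $\tilde G$ acts on the circle $\mathbb B=L/\langle\tau\rangle$.

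Take a prepared sequence in $G_0$, and apply (5.1) with $R$ of class $-\alpha$. Put $y=c_-(N)$. Every $x\in(y,\tau y)$ equals $c_+(C)$ for some $C$ crossing $N$, so $\tilde g_ix\to c_+(\tilde A)$. By monotonicity the convergence is locally uniform. Thus $\tilde g_i$ collapses on $\mathbb B$.

Since $T$ commutes with $\tilde g_i$, it fixes their attracting point in $\mathbb B$. By minimality, $T$ acts trivially on $\mathbb B$. So $G$ acts on $\mathbb B$, and $c_\pm$ induce a continuous equivariant surjection $\mathcal C\to\mathbb B$. The action is continuous because $\mathcal C$ is compact.

Every divergent sequence in $G$ has a collapsing subsequence. By (T3), the action is conjugate to one given by a homomorphism $G\to\mathrm{PGL}(2,\mathbb R)$. The collapsing property makes this homomorphism proper. This proves (3). ∎

*Remark.* We found that $T=\tau^k$ for some $k\ge1$. So $G_0$ acts on $L/\langle T\rangle$ through $\mathrm{PSL}_k(2,\mathbb R)$, and $c_\pm$ semi-conjugate its actions on the cyclically ordered sets $\mathcal C_\pm$ to this action. Monclair's finite covers thus appear in every dimension.

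## 6. Separating horizons

Suppose now that every horizon $C$ separates $M$ into a future side $F(C)$ and a past side $P(C)$. Then $n\ge2$. We prove (4).

### 6.1. Any two horizons cross

Write $C<C'$ if $C'\subset F(C)$ and $C\subset P(C')$. We claim that this $G$-invariant relation is equivalent to
$$S_{C'}\subset F(C)\quad\text{and}\quad S_C\subset P(C').$$
A future-directed null geodesic not contained in a horizon can meet it only transversally, passing from its past side to its future side. Suppose $C$ and $C'$ cross at $z$. If $t(z)\le0$, the generator of $C$ through $z$ violates the second inclusion. If $t(z)\ge0$, the generator of $C'$ violates the first. So the inclusions force disjointness, and the claim follows by connectedness.

Consequently $<$ is an open relation. Moreover, two horizons close to the same horizon are comparable if their traces are disjoint.

**Proposition 6.1.** *We have $\Lambda=\mathcal C$, the action on $\mathcal C$ is minimal, and any two distinct horizons cross. If $C_i\ne C_i'$ have the same limit, they meet at a point of $\Sigma$ for large $i$.*

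*Proof.* Let $X\subset\mathcal C$ be a minimal set.

*Step 1.* The set of $C\in X$ such that $C<C'$ for some $C'\in X$ is open and invariant. It omits any minimiser on $X$ of $\mathrm{vol}(F(C)\cap\Sigma)$, so it is empty. Thus the last assertion of the proposition holds within $X$. In particular, each $A\in X$ crosses all other members of $X$ close to it.

*Step 2. If a horizon $N$ is disjoint from $A\in X$, it is disjoint from all members of $X$ close to $A$.*

If $N$ and $A$ are comparable, this follows from openness. Otherwise $F(A)\cap F(N)$ or $P(A)\cap P(N)$ is empty. Then no horizon crosses both $A$ and $N$. If one did, Lemma 2.3(b) would give $g_i$ such that $g_iA$ and $g_iN$ have the same limit, and both intersections would be non-empty. Now apply Step 1.

*Step 3. Every $A\in X$ meets every horizon.*

Suppose $N\subset P(A)$, the other case being symmetric. Take $g_i:R\rightsquigarrow A$. Applying $g_i^{-1}$ to a member of $X$ that crosses $A$ shows that $R\in X$. After extraction, $g_i^{-1}N\to N_\infty$.

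Let $C\in X$ cross $R$. Then $g_iC\to A$, so Step 2 gives $N\subset P(g_iC)$ for large $i$. Hence $N_\infty\subset P(C)\cup C$. In particular $N_\infty\ne R$. Letting $C\to R$ gives $N_\infty\subset P(R)\cup R$. So $N_\infty$ does not cross $R$, and
$$N_\infty\subset P(R).\tag{6.1}$$

Let $U_i\subset\Sigma$ be the past side of the component of $W_i^+$ near $S_A$. For large $i$ it contains $S_N$. Follow a generator of $N$ from $\Sigma$ to $g_i\Sigma$. Unless this segment is a point, its interior lies strictly between the two hypersurfaces, and its projection to $\Sigma$ avoids $\{f_{g_i}=0\}$. Hence $N\cap g_i\Sigma$ projects into $U_i$.

Equivalently, the trace of $g_i^{-1}N$ lies in $\bar g_i^{-1}U_i$. By Lemma 2.3(c), this is the future side of the component of $W_i^-$ near $S_R$. In the limit, $S_{N_\infty}\subset F(R)\cup R$, contradicting (6.1).

*Step 4.* Let $H\in\Lambda$. A member of $X$ not contained in $H$ crosses all components of $H$. By Lemma 2.3(b), $H$ is connected. Take $g_i:R\rightsquigarrow H$ and $C\in X\setminus\{R\}$. Then $H=\lim g_iC\in X$. Thus $\Lambda=\mathcal C=X$. ∎

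We now denote horizons by $p,q,r$. If $g_i:p\rightsquigarrow a$, then $g_iq\to a$ for every $q\neq p$.

### 6.2. Euclidean charts on $\mathcal C$

Let $\mathcal A_q=\{u\in C^\infty(S_q):\mathrm{II}(u)=0\}$. If non-empty, this is a Euclidean affine space modelled on $E_q$.

**Lemma 6.2.** *For $p\ne q$ there is a unique $\sigma^q_p\in\mathcal A_q$ whose graph meets $q\subset\mathbb R\times S_q$ exactly in $p\cap q$. If $g_i:p\rightsquigarrow a$, then $q\cap g_i^{-1}\Sigma$ is the graph of a function $u_i^q$, and $u_i^q\to\sigma_p^q$ in $C^2$. The map $p\mapsto\sigma^q_p$ is continuous and injective.*

*Proof.* We have $u_i^q=g_i^{-1}\cdot0$, where $0$ is the zero function on $S_{g_iq}$. Lemma 2.3(a), applied at a point $z\in p\cap q$, gives $\lambda(g_i,q)\to\infty$. The tensors $B_0$ are uniformly bounded over $\mathcal C$. By (3.3), $\mathrm{II}(u_i^q)\to0$ uniformly.

By transversality, the 1-jet of $u_i^q$ at $\pi_qz$ converges. Estimate (3.1), applied to $u_i^q-u_j^q$, shows that $u_i^q$ converges in $C^2$ to a solution of $\mathrm{II}=0$. The equation makes this solution smooth. A point of $q$ lies on its graph exactly when it is a limit of points of $q\cap g_i^{-1}\Sigma$, that is, when it lies in $p$.

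Uniqueness and continuity follow from (3.1), because the 1-jet at $\pi_qz$ is determined by a transverse intersection.

Finally, suppose $\sigma^q_p=\sigma^q_r$. Then $p\cap q=r\cap q$. Only two null hyperplanes contain a tangent space of this submanifold, and one of them is tangent to $q$. So $p$ and $r$ are tangent, and $p=r$. ∎

We will show that the transition maps between these charts are Möbius transformations.

**Lemma 6.3.** *For $q\ne r$ there is an isometry $\psi:S_q\to S_r$ with $\psi\circ\pi_q=\pi_r$ on $q\cap r$, such that $\psi^*\omega_r=-\omega_q$ and $\psi^*Q_r(X,X)=Q_q(X,X)$ for all $X$.*

*Proof.* Take $h_i:r\rightsquigarrow a$, with limiting isometry $\varphi:S_r\to S_a$. After extraction, the isometries $\hat h_i:S_q\to S_{h_iq}$ converge to an isometry $\chi:S_q\to S_a$ that preserves $\omega$ and $Q$. Lemma 2.3(a) gives $\chi\circ\pi_q=\varphi\circ\pi_r$ on $q\cap r$. Put $\psi=\varphi^{-1}\chi$. It remains to study $\varphi$.

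Choose future null normal frames $(\ell_i^\pm,\underline\ell_i^\pm)$ along $W_i^\pm$ with $\langle\ell_i^\pm,\underline\ell_i^\pm\rangle=-1$. Choose them to converge in $C^1$, with $\ell_i^-\to\ell_r$ and $\ell_i^+\to\ell_a$. The forms $\omega_i^\pm=-\langle\nabla\ell_i^\pm,\underline\ell_i^\pm\rangle$ converge uniformly to $\omega_a$ and $\omega_r$ respectively.

By Lemma 2.3(a), for large $i$ the differential $dh_i$ exchanges the two null directions:
$$dh_i(\underline\ell_i^-)=e^{-f_i}\ell_i^+,\qquad dh_i(\ell_i^-)=e^{f_i}\underline\ell_i^+ .$$
Hence $\omega_i^-+h_i^*\omega_i^+=df_i$. The limit $\omega_r+\varphi^*\omega_a$ has zero integral on every loop. It is therefore exact and co-closed, so it is zero.

Finally, $Q(X,X)=-\langle\mathrm{Rm}(\ell,X)X,\underline\ell\rangle$ is symmetric in $\ell$ and $\underline\ell$. Passing to the limit shows that $\varphi$ preserves it. ∎

Fix such a $\psi$ for each pair $(q,r)$.

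**Lemma 6.4.** *Let $p,q,r$ be distinct, and let $g_i:p\rightsquigarrow a$. Then $\omega_q=0$, the limit $\kappa=\lim\lambda(g_i,q)/\lambda(g_i,r)$ exists in $(0,\infty)$, and*
$$\psi^*(\sigma^r_p-\sigma^r_q)=\kappa\,(\sigma^q_p-\sigma^q_r).\tag{6.2}$$

*Proof.* Put $v=\sigma^q_p-\sigma^q_r$ and $w=\psi^*(\sigma^r_p-\sigma^r_q)$. Both are non-zero, so by (3.1) their differentials do not vanish at their zeros. They are the $C^2$ limits of
$$v_i=u_i^q-\sigma^q_r,\qquad w_i=\psi^*(u_i^r-\sigma^r_q).$$

Since $g_iq$ and $g_ir$ both tend to $a$, Proposition 6.1 gives points $z_i\in q\cap r\cap g_i^{-1}\Sigma$. Both $v_i$ and $w_i$ vanish at $x_i=\pi_qz_i$. Pass to a subsequence with $x_i\to x$.

Let $\nu_i$ be the unit normal of $g_i^{-1}\Sigma$ at $z_i$. Identify $X\in T_{z_i}(q\cap r)$ with its projection to $S_q$. The vectors $X+dv_i(X)\ell_q$ and $X+dw_i(X)\ell_r$ are both orthogonal to $\nu_i$. Therefore $dw_i=\kappa_i\,dv_i$ at $x_i$, where
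$$\kappa_i=\frac{\langle\ell_q,\nu_i\rangle}{\langle\ell_r,\nu_i\rangle}=\frac{\lambda(g_i,q)}{\lambda(g_i,r)}\cdot\frac{\langle\ell_{g_iq},\nu\rangle}{\langle\ell_{g_ir},\nu\rangle}(g_iz_i).$$
The last factor tends to $1$. Since $v(x)=w(x)=0$, both $dv(x)$ and $dw(x)$ are non-zero. So $\kappa_i\to\kappa\in(0,\infty)$ and $dw(x)=\kappa\,dv(x)$.

By (3.2) and Lemma 6.3, along any geodesic of $S_q$ the functions $e^\Omega v$ and $e^{-\Omega}w$ solve the same linear second-order equation. Here $\Omega$ is a primitive of $\omega_q$ along the geodesic.

Along geodesics starting at $x$, with $\Omega(0)=0$, this gives $w=\kappa e^{2\Omega}v$. These geodesics cover $S_q$. So $v$ and $w$ have the same signs and the same regular zero set $Z$. Hence $w=e^fv$ with $f$ smooth.

Let $x'\notin Z$. On a geodesic from $x'$ that meets $Z$, the two solutions have a common zero, so they are proportional. Thus $df=2\omega_q$ on its initial velocity. Such velocities fill an open set, because a shortest geodesic from $x'$ to $Z$ meets $Z$ transversally.

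It follows that $df=2\omega_q$ off $Z$, and hence everywhere. Since $\omega_q$ is co-closed, it vanishes, and $w=\kappa v$. Finally, $\kappa=\|w\|/\|v\|$ does not depend on the subsequence, so the full limit exists. ∎

As all the forms $\omega$ vanish, $\psi^*:E_r\to E_q$ is a linear isometry. Put $d_q(p,r)=\|\sigma^q_p-\sigma^q_r\|$.

**Lemma 6.5.** *For fixed $q\ne r$, the product $d_q(p,r)\,d_r(p,q)$ is independent of $p\notin\{q,r\}$.*

*Proof.* Label four distinct horizons $1,2,3,4$. We must prove
$$\frac{d_1(2,3)}{d_1(2,4)}=\frac{d_2(1,4)}{d_2(1,3)}.\tag{6.3}$$
We use an elementary fact, familiar from ideal hyperbolic tetrahedra.

$(*)$ *If numbers $x_{ij}=x_{ji}$ on the edges of a tetrahedron have the same sum at each vertex, then opposite edges carry equal numbers.*

Indeed, adding the sums at vertices $1,2$ and subtracting those at $3,4$ gives $2x_{12}-2x_{34}=0$.

Let $\Delta_i\subset\mathcal A_i$ be the triangle with the three distinct vertices $\sigma^i_j$, $j\ne i$. Let $\theta_{ij}$ be its angle at $\sigma^i_j$. By (6.2), $\theta_{ij}=\theta_{ji}$. The angles of each triangle sum to $\pi$, so $(*)$ gives
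$$\theta_{12}=\theta_{34},\qquad\theta_{13}=\theta_{24},\qquad\theta_{14}=\theta_{23}.$$
If the triangles are non-degenerate, the law of sines turns (6.3) into $\sin\theta_{14}/\sin\theta_{13}=\sin\theta_{23}/\sin\theta_{24}$, which holds.

Otherwise all four triangles are degenerate, and we use the value of $\kappa$. For each $p$, fix $g_i:p\rightsquigarrow a$ and $q_0\ne p$. Put $b_p(q)=\lim\lambda(g_i,q)/\lambda(g_i,q_0)$. By Lemma 6.4,
$$b_p(q)\,d_q(p,r)=b_p(r)\,d_r(p,q).\tag{6.4}$$
Multiplying over the cyclic permutations of $p,q,r$ gives
$$b_p(q)b_q(r)b_r(p)=b_q(p)b_r(q)b_p(r).$$
Fix a horizon $o$, and rescale each $b_p$ with $p\neq o$ so that $b_p(o)=b_o(p)$. Then $\beta_{pq}=b_p(q)$ is symmetric. By (6.4), the quantity $\beta_{pq}\beta_{qr}d_q(p,r)$ is symmetric in $p,q,r$.

Let $y_j$ be the value of this quantity on the triple complementary to $j$. Put $m_{ij}=\beta_{ij}y_iy_j$. For $\{i,j,k,l\}=\{1,2,3,4\}$,
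$$d_i(k,l)=\frac{m_{ij}}{y_i\,\beta_{ij}\beta_{ik}\beta_{il}}.$$
The denominator depends only on $i$. In a degenerate triangle, the side opposite the angle $\pi$ is the sum of the other two. Hence $\sum_{j\ne i}m_{ij}\cos\theta_{ij}=0$ for each $i$.

All these cosines are $\pm1$, so $(*)$ gives $m_{14}=m_{23}$ and $m_{13}=m_{24}$. The two sides of (6.3) are $m_{14}/m_{13}$ and $m_{23}/m_{24}$, so they are equal. ∎

### 6.3. End of the proof

Define $\iota_q:\mathcal C\to\mathcal A_q\cup\{\infty\}$ by $\iota_q(p)=\sigma^q_p$ and $\iota_q(q)=\infty$. Lemmas 6.4 and 6.5 give a constant $c_{qr}>0$ with
$$\psi^*(\sigma^r_p-\sigma^r_q)=c_{qr}\,\frac{\sigma^q_p-\sigma^q_r}{\|\sigma^q_p-\sigma^q_r\|^2}.$$
Thus $\iota_r$ is $\iota_q$ followed by an inversion and a Euclidean isometry. Since $\iota_q$ is continuous off $q$ and $\iota_r$ is continuous off $r$, both are continuous everywhere. So $\iota_q$ embeds $\mathcal C$ in a Möbius sphere of dimension at most $n$.

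By (3.3), each $g\in G$ induces a similarity $\mathcal A_q\to\mathcal A_{gq}$, which sends $\sigma^q_p$ to $\sigma^{gq}_{gp}$. Composing with the transition from $\iota_{gq}$ to $\iota_q$ shows that $g$ acts on $\iota_q(\mathcal C)$ as the restriction of a Möbius transformation.

Let $\mathbb S^k$, with $1\le k\le n$, be the smallest round sphere containing the infinite set $\iota_q(\mathcal C)$. A Möbius transformation of $\mathbb S^k$ is determined by its restriction to this set. We obtain a homomorphism
$$\rho:G\to\mathrm{Isom}(\mathbb H^{k+1})\subset\mathrm O^+(1,n+1).$$

If $g_i\to g$, then $\rho(g_i)\to\rho(g)$ pointwise on $\iota_q(\mathcal C)$. The Möbius group acts properly on triples of distinct points, so $\rho(g_i)\to\rho(g)$. Hence $\rho$ is continuous.

If $g_i\to\infty$, then along a prepared subsequence all points of $\mathcal C$ but one are sent towards a single limit. So $\rho(g_i)$ cannot converge, and $\rho$ is proper.

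Finally, $\iota_q(\mathcal C)$ is closed, invariant and infinite, so it contains the non-empty limit set of $\rho(G)$. By minimality the two sets are equal. This proves (4) and completes the proof of the Theorem. ∎
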